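\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bo}{\partial\Omega}
\newcommand{\ta}{\mathsf{t}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
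\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\title[The inverse transmission problem in anisotropic elasticity]{The inverse transmission problem\\ in linear anisotropic elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider elastic waves in a bounded three dimensional body whose density and anisotropic stiffness tensor are smooth between unknown interfaces and jump across them. If there is a foliation that is strictly convex for the P waves, then the Dirichlet-to-Neumann map on a finite time interval determines the interfaces, the density and all 21 moduli. The stiffness tensor has to satisfy an explicit pointwise algebraic condition, which is generic. Media with planes of symmetry are determined within their symmetry class. We assume nothing about the S rays or about the jumps, so waves may be trapped by total internal reflection. One step of the proof is a unique continuation theorem for anisotropic elastic waves that start from rest.
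\end{abstract}
\maketitle

\section{Introduction}

This paper is about recovering a layered anisotropic elastic body from waves observed on its surface. Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. A \emph{layered medium} $m=(\rho,\cc)$ consists of a density and a stiffness tensor which are smooth up to $\bo$ and up to each side of finitely many disjoint closed smooth surfaces in $\Omega$, the \emph{interfaces}. The two limits of $m$ are required to differ at each point of an interface. The displacement solves
\begin{equation}\label{wave}
\rho\,\p_t^2u-\dv(\cc\nabla u)=0
\end{equation}
weakly, so that $u$ and the traction $(\cc\nabla u)\nu$ are continuous across the interfaces. The Dirichlet-to-Neumann (DN) map $\Lambda^T$ takes the value on $(0,T)\times\bo$ of a solution vanishing for $t<0$ to its traction there. The question is whether $\Lambda^T$ determines $m$. The model to keep in mind is the Earth, which is both layered and anisotropic.

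Stefanov, Uhlmann and Vasy \cite{SUV} treated isotropic media. They recover the interfaces and the two wave speeds, assuming that each speed admits a strictly convex foliation and increases across every interface. The second assumption rules out total internal reflection. Without it, the rays that are almost tangent to an interface from below never get out, and these are the rays on which layer stripping relies. Related results, including the recovery of the density, are in \cite{CHKU,BHKU}. For smooth isotropic media, uniqueness has recently been obtained with no geometric assumption \cite{OA,DDDZ}.

Our main result, Theorem~\ref{thm_main}, is the following. \emph{Suppose that $m$ is regular at each point, in the sense of Definition~\ref{def_reg}, and that its interfaces are leaves of a foliation which is strictly convex for the P waves. Then for $T$ large, $\Lambda^T$ determines the interfaces, $\rho$ and $\cc$ in the foliated region, among all layered media.} Regularity is an algebraic condition on the slowness surface. Among the tensors whose P wave is faster than the S waves in all directions, it holds outside a proper algebraic set. If $m$ has planes of symmetry, we prove the same result among the media with those planes of symmetry. In this way we cover monoclinic, orthotropic, tetragonal, trigonal and cubic media, see Proposition~\ref{pr_generic}. The jumps are arbitrary, and so is the behavior of the S rays, which may be trapped or pass through acoustic axes. The second medium need not be regular or convexly foliated.

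Much less is known for anisotropic media than for isotropic ones. There are uniqueness results for piecewise constant tensors, and for piecewise analytic ones with symmetries \cite{CNO,HNZ}. Some of the parameters of a transversely isotropic medium are recovered from travel times in \cite{HUV,Zou}. For general smooth tensors, Ilmavirta, Salo, Schl\"uter and Windisch \cite{ISSW} showed that a generic pair of media with the same DN map agree on $\bo$. They present this as a first step toward the conjecture that generic media are determined in the interior. Theorem~\ref{thm_main} gives interior uniqueness under the foliation condition, with interfaces allowed. The determination of the full Taylor series at the boundary, left open in \cite{ISSW}, is part of the proof.

There are two difficulties. The first is to move the data through the layers that are already known. Propagation of singularities cannot do this when there is total reflection. In the isotropic case one can use unique continuation \cite{EINT}, but the anisotropic system has multiple complex characteristics, and for such operators unique continuation can fail even if the coefficients are smooth \cite{Plis}. We show in Theorem~\ref{thm_uc} that it does hold for waves starting from rest. As in the work of Tataru \cite{Tataru} and of Robbiano and Zuily \cite{RZ}, we use the independence of the coefficients of time. The additional point is that a first arrival time can be read from the Laplace transform along any ray in the upper half-plane, and one can choose a ray that misses the multiple characteristics.

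The second difficulty is to recover 22 functions just below a convex surface. We do not use travel times for this. Instead we test the difference of the two media against pairs of P beams of complex frequency, almost tangent to the surface and crossing at a small angle. The exponential weights are chosen so that the S waves are controlled by an energy identity, whatever their multiplicities are. This shows that the linearized P--P scattering amplitude of the difference vanishes at small angles. It then vanishes for all pairs of modes, because the P and the S sheets belong to one irreducible surface. The idea of continuing from one polarization to the others is due to de~Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV}, and a similar amplitude appears in \cite{ISSW}. Layer stripping along a convex foliation goes back to \cite{UV,SUV16}.

We do not settle the problem for all media. The foliation condition is needed in our proof, and planes of symmetry, if there are any, have to be known. Isotropic and transversely isotropic tensors are not regular, so our theorem is a counterpart of the one in \cite{SUV} and does not contain it.

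\section{Preliminaries}

\subsection{The elastic system}
A stiffness tensor satisfies $\cc_{ijkl}=\cc_{jikl}=\cc_{klij}$, and the form $\cc(A,B)=\cc_{ijkl}A_{ij}B_{kl}$ is positive definite on real symmetric matrices. By an \emph{elastic tensor} we mean any complex tensor with these symmetries. An elastic tensor is determined by the biquadratic form $\cc(p\otimes\xi,p\otimes\xi)$, and the forms arising in this way are exactly those symmetric in $p$ and $\xi$. Dot products and the pairing $\langle\cdot,\cdot\rangle$ are bilinear, while $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2$. The letters $c$ and $C$ denote positive constants.

The Christoffel matrix is $\Gamma_{ik}(x,\xi)=\rho^{-1}\cc_{ijkl}\xi_j\xi_l$. For real $\xi\neq0$, let $H(x,\xi)^2$ be its largest eigenvalue, with $H>0$. Suppose that this eigenvalue is simple. Then $H$, the Hamiltonian of the P waves, is smooth, and it is holomorphic in $\xi$ near the real domain. The Hessian of $H^2$ in $\xi$ is positive definite, since $H^2$ is touched from below by the positive forms $p\cdot\Gamma(\xi)p$, $|p|=1$. Hence the group velocity $V=\nabla_\xi H$ satisfies
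\begin{equation}\label{convex}
1-V(\zeta)\cdot\zeta_0\ge c|\zeta-\zeta_0|^2\quad\text{if }H(\zeta)=H(\zeta_0)=1 .
\end{equation}
We write $\{H,f\}=\nabla_\xi H\cdot\nabla_xf-\nabla_xH\cdot\nabla_\xi f$ for the derivative along the P rays.

\subsection{The slowness surface. Regular media}
Fix $x$ and put
\[
D(\xi,\omega)=\det(\Gamma(\xi)-\omega^2),\qquad X=\{D=0\}\subset\PP^3,\qquad X_0=X\cap\{\omega=0\}\subset\PP^2,
\]
where the projective spaces are complex. Points of $X\setminus X_0$ are written as $\zeta=\xi/\omega\in\C^3$. The projection of the sextic curve $X_0$ from a point $\kappa\in\PP^2$ is a branched covering of $\PP^1$. It has degree six, or five if $\kappa$ is a smooth point of $X_0$.

Let $\M$ be a finite set of orthogonal reflections in planes which leave $\cc$ invariant. We call its elements \emph{mirrors}. The main case is $\M=\emptyset$.

\begin{definition}\label{def_reg}
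The medium is \emph{regular} at $x$, relative to $\M$, if
\begin{itemize}
\item[(R1)] the largest eigenvalue of $\Gamma(\xi)$ is simple for all real $\xi\ne0$;
\item[(R2)] $X_0$ is nonsingular and meets every line of $\PP^2$ in at least four distinct points;
\item[(R3)] the monodromy group of the projection of $X_0$ from $\kappa$ is doubly transitive, unless $\kappa$ is the normal of a mirror in $\M$;
\item[(R4)] $X$ contains no line.
\end{itemize}
\end{definition}

Recall that a matrix is \emph{cyclic} if all its eigenspaces are one dimensional. The matrices commuting with it are then polynomials in it.

\begin{lemma}\label{lem_cyclic}
Assume \textup{(R2)}. Then $X$ is irreducible, and $\Gamma(\xi)-\omega^2$ has rank less than two at only finitely many points of $X$, none of them on $X_0$. In particular, $\Gamma(\xi)$ is cyclic outside finitely many lines in $\C^3$. A matrix polynomial, homogeneous of degree $0$ or $1$, that commutes with $\Gamma(\xi)$ is scalar.
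\end{lemma}

\begin{proof}
Since $X_0$ is nonsingular, $X$ is irreducible and its singular set misses the plane $\omega=0$. So that set is finite. It contains all points where the rank is less than two. A commuting matrix equals $f_0+f_1\Gamma+f_2\Gamma^2$, with $f_j$ holomorphic outside a set of codimension two, hence entire. By homogeneity, $f_1=f_2=0$.
\end{proof}

\subsection{The resolvent}
Here the media are defined on $\R^3$ and are only bounded, measurable and uniformly positive. Throughout the paper,
\[
P(\omega)u=-\dv(\cc\nabla u)-\omega^2\rho u,\qquad \gamma=\Im\omega>0 .
\]
For a real Lipschitz function $\psi$, the operator $e^{-\i\omega\psi}P(\omega)e^{\i\omega\psi}$ is a quadratic polynomial in $\omega$ with formally self-adjoint coefficients. Therefore
\begin{equation}\label{energy}
-\Im\big(\omega^{-1}e^{-\i\omega\psi}P(\omega)e^{\i\omega\psi}z,z\big)
=\gamma\int\Big(|\omega|^{-2}\cc(\nabla z,\nabla\bar z)+\rho\,\bar z\cdot\big(1-\Gamma(x,\nabla\psi)\big)z\Big)\d x .
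\end{equation}
Take $\psi=0$ and use Korn's inequality. We see that $G(\omega)=P(\omega)^{-1}:H^{-1}\to H^1$ exists and has norm $O(|\omega|)$ for $\gamma\ge1$. It is symmetric with respect to $\langle\cdot,\cdot\rangle$. If $\varphi$ is bounded and Lipschitz, and $H(x,\nabla\varphi)\le1-\delta$, then \eqref{energy} also gives
\begin{equation}\label{agmon}
\|e^{\gamma\varphi}G(\omega)F\|\le C_\delta\|e^{\gamma\varphi}F\|,\qquad\gamma\ge1 .
\end{equation}

A tilde marks the objects associated with a second medium $\tilde m$.

\begin{definition}
Two media are \emph{matched} on an open set $U$ if $m=\tilde m$ in $U$ and, for some $C$ and $n$,
\begin{equation}\label{matched}
\|(G-\tilde G)(\omega)F\|_{H^1(U)}\le C|\omega|^ne^{-\gamma}\big(\|F_0\|+\|F_1\|\big),\qquad\gamma\ge1,
\end{equation}
for all $F=F_0+\dv F_1$ with $F_0,F_1\in L^2$ vanishing outside $U$.
\end{definition}

By the Paley--Wiener theorem, \eqref{matched} holds if the two causal Green's functions agree on $U\times U$ for $t<1$.

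\begin{lemma}\label{lem_surgery}
Media matched on $U$ remain so if both are changed in the same way in $U$.
\end{lemma}

\begin{proof}
Mark the new objects by primes and put $E=P-P'=\tilde P-\tilde P'$. This operator maps $H^1(U)$ to sources of the kind allowed in \eqref{matched}. Let $F'=F+EG'F$. Then $G'F=GF'$ and $\tilde P'\tilde GF'=F+E(G-\tilde G)F'$. Thus $(G'-\tilde G')F=(1+\tilde G'E)(G-\tilde G)F'$.
\end{proof}

\section{The linearized scattering amplitude}

In this section the medium is constant and regular, and $\rho=1$. Let $\dot m=(\dot\rho,\dot\cc)$ consist of a complex number and an elastic tensor. For smooth points $\zeta,\zeta'$ of $X$, choose nonzero polarizations with $\Gamma(\zeta)p=p$ and $\Gamma(\zeta')p'=p'$, and put
\begin{equation}\label{amp}
\A(\zeta,\zeta')\dot m=\dot\cc(p\otimes\zeta,p'\otimes\zeta')-\dot\rho\,p\cdot p' .
\end{equation}
This is the amplitude of scattering from $\zeta$ to $\zeta'$ by the perturbation $\dot m$.

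\subsection{Directions that are not normal to a mirror}
Let $\kappa\in\C^3\setminus0$. Let $Y_\kappa$ be the set of ordered pairs of distinct points of $X\cap\C^3$ lying on a line of direction $\kappa$ over which the projection of $X$ from $(\kappa,0)$ is unbranched. The monodromy group of this projection contains the one in (R3). So $Y_\kappa$ is a connected complex surface unless $\kappa$ is normal to a mirror.

\begin{proposition}\label{pr_amp}
Suppose that $\kappa$ is not normal to a mirror in $\M$. If $\A\dot m=0$ on a nonempty open subset of $Y_\kappa$, then $\dot m=0$.
\end{proposition}

\begin{proof}
By analytic continuation, $\A\dot m=0$ on $Y_\kappa$. Define a matrix polynomial $Q$ of degree two by
\[
p'\cdot Q(\xi)p=\dot\cc\big(p\otimes\xi,p'\otimes(\xi-\kappa)\big)-\dot\rho\,p'\cdot\Gamma(\xi)p ,
\]
and consider the equation
\begin{equation}\label{sylv}
\Gamma(\xi-\kappa)S-S\Gamma(\xi)=Q(\xi).
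\end{equation}
It has a unique solution outside the set $Z$ where $\Gamma(\xi)$ and $\Gamma(\xi-\kappa)$ share an eigenvalue.

We show first that $S$ is a polynomial. If $\xi\notin\C\kappa$ and $\C\xi\subset Z$, then $D(t\xi-\kappa,t\omega)=0$ for some $\omega$ and all $t$, against (R4). So $Z\neq\C^3$, and no component of $Z$ is a cone with vertex $0$. In the same way, none is a cone with vertex $\kappa$. At a generic point of $Z$, each of the two matrices therefore has distinct nonzero eigenvalues, and a coincidence $z(\xi)=z'(\xi-\kappa)=\omega^2$ of eigenvalues gives a point $(\xi/\omega,(\xi-\kappa)/\omega)$ of $Y_\kappa$. The difference $z'(\xi-\kappa)-z(\xi)$ has nonzero gradient there. Otherwise Euler's identity would give $\kappa\cdot\nabla z=0$, and the projection would be branched. In the eigenbases, the entries of $S$ are $p'\cdot Qp/(z'-z)$, and the numerator vanishes wherever the denominator does. So the rational function $S$ has no poles.

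Write $S=S_0+\dots+S_d$ with $S_j$ homogeneous of degree $j$ and $d\ge1$. The top degree terms of \eqref{sylv} say that $S_d$ commutes with $\Gamma$. If $d\ge2$, the next terms give $[\Gamma,S_{d-1}]=(\kappa\cdot\nabla\Gamma)S_d$. In an eigenbasis of $\Gamma$ the left side has zero diagonal, $S_d$ is diagonal, and the diagonal entries $\kappa\cdot\nabla z$ of $\kappa\cdot\nabla\Gamma$ are generically nonzero. So $S_d=0$. By Lemma~\ref{lem_cyclic}, we are left with $S=S_0+a\cdot\xi$ for some $a\in\C^3$.

The terms of degree two show that $[\Gamma,S_0]$ is symmetric. Hence the symmetric part of $S_0$ commutes with $\Gamma$ and is scalar. The terms of degree zero give $\Gamma(\kappa)S_0=0$, so $S_0$ has rank at most one. These two facts imply $S_0=0$. The terms of degree one now read
\[
(a\cdot\xi)\Gamma(\kappa)p=-\big(\dot\cc(p\otimes\xi)\big)\kappa .
\]
The right side is symmetric in $p$ and $\xi$, and $\Gamma(\kappa)$ has rank at least two, so $a=0$. Thus $Q=0$. Its quadratic part gives $\dot\cc=\dot\rho\,\cc$, and then its linear part gives $\dot\rho\,\Gamma(\kappa)=0$.
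\end{proof}

\subsection{Normals of mirrors}
If $\kappa$ is normal to a mirror $R$, then $Y_\kappa$ is disconnected, and the P waves reach only the component formed by the pairs $(\zeta,R\zeta)$.

\begin{proposition}\label{pr_mirror}
Let $R\in\M$ and let $\dot\cc$ be invariant under $R$. If $\A(\zeta,R\zeta)\dot m=0$ on a nonempty open subset of $X$, then $\dot m=0$.
\end{proposition}

\begin{proof}
The identity holds on all of $X$, with $p'=Rp$. Considering real points, we may assume that $\dot m$ is real. By invariance, $\cc'(A,B)=\dot\cc(A,RBR)$ is an elastic tensor. Let $\Gamma'$ be its Christoffel matrix. The symmetric matrix $\Gamma'-\frac12\dot\rho(R\Gamma+\Gamma R)$ has zero diagonal in an eigenbasis of $\Gamma$. So for generic $\xi$ it equals $[\Gamma,K]$ with $K(\xi)$ skew. The map $K\mapsto[\Gamma,K]$ is injective on skew matrices wherever $\Gamma$ is cyclic. Hence $K$ is holomorphic outside a set of codimension two. Being homogeneous of degree zero, it is a constant real matrix. With $L=\dot\rho R+2K$ we get
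\[
\cc'(p\otimes\xi,p\otimes\xi)=\cc(Lp\otimes\xi,p\otimes\xi).
\]

Let $J_w$ be the matrix of the cross product with $w$. The left side above is symmetric in $p$ and $\xi$, and $p\otimes\xi-\xi\otimes p=-J_{p\times\xi}$. So the symmetric matrix $\sigma(w)=\cc(LJ_w)$ vanishes as a form on $w^\perp$. This means that $\sigma(w)=w\otimes b+b\otimes w$, where $b$ is holomorphic on $\C^3\setminus0$ and of degree zero, hence a constant real vector. Then
\[
\cc(LJ_b,LJ_b)=2b\cdot LJ_bb=0 .
\]
Positivity of $\cc$ gives $\sigma(b)=0$, so $b=0$, and then $LJ_w$ is skew for all $w$. Thus $L^T\xi\cdot(w\times\xi)=0$ for all $w$ and $\xi$, and $L$ is scalar. Its symmetric part is $\dot\rho R$. Hence $\dot\rho=0$, $L=0$ and $\cc'=0$.
\end{proof}

\section{Unique continuation for waves starting from rest}

In this section $m$ is smooth near a compact set $K$ and satisfies (R2) on $K$.

\subsection{The choice of the frequency}

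\begin{lemma}\label{lem_good}
There is $A>0$ with the following property. If $x\in K$, $\nu\in\R^3$ and $|\nu|\ge A$, then there is $\theta_0$ with $\Im\theta_0>0$ which is not a multiple root of $\theta\mapsto D(x,\xi+\theta\nu,\theta)$ for any $\xi\in\R^3$.
\end{lemma}

\begin{proof}
Suppose not. After rotations, we get a convergent sequence of tensors, with limit satisfying (R2), for which the claim fails with $\nu=e_3/\eps_n$, where $\eps_n\to0$. Take $\theta=\eps_n(\sigma+\i)$ with $0\le\sigma\le1$. For each such $\sigma$ there is a point $(\xi',\xi_3)$, with $\xi'\in\R^2$ and $\Im\xi_3=1$, where
\begin{equation}\label{bad}
D_n=(\p_{\xi_3}+\eps_n\p_\omega)D_n=0,\qquad\omega=\eps_n(\sigma+\i).
\end{equation}
These points are bounded by ellipticity. They accumulate only at multiple roots of $\det\Gamma(\xi',\cdot)$, where $\xi'\neq0$. Write $\xi'=r(\cos\vartheta,\sin\vartheta)$, $\xi_3=r\mu$ and $\omega^2=r^2z$, so that $r=1/\Im\mu$. There are finitely many possible limits $(\vartheta_0,\mu_0)$. Passing to a subsequence, we may assume that one of them is approached for $\sigma$ in sets $I_n$ of measure at least $c$.

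The root $\bar\mu_0$ has the same multiplicity as $\mu_0$, so by (R2) both are exactly double. Since $X_0$ is nonsingular, $\p_\vartheta D\ne0$ there. Hence $D_n=0$ is locally equivalent to $\vartheta=\Theta_n(\mu,z)$, where $\Theta_n$ is holomorphic and has a nondegenerate critical point $\mu_n(z)$ in $\mu$. Let $f_n(z)$ be the critical value. The limit of $f_n$ is not constant. If it were, $D$ would have a repeated factor over the real plane $\vartheta=\vartheta_0$. The symmetric matrix $\Gamma$ would have a multiple eigenvalue on that whole plane, contrary to Lemma~\ref{lem_cyclic}. Consequently there are positive $a_n\to0$ such that, along a subsequence,
\[
a_n^{-1}\big(f_n(\eps_n^2y)-f_n(0)\big)\to g(y)
\]
locally uniformly, where $g$ is a nonconstant polynomial. One can take for $a_n$ the largest modulus of a Taylor coefficient of the numerator.

At a solution of \eqref{bad} we have $z=\eps_n^2(\Im\mu)^2(\sigma+\i)^2$ and $\p_\mu\Theta_n=O(\eps_n^2)\p_z\Theta_n$. Therefore $\mu-\mu_n(z)=O(\eps_n^2|f_n'(z)|)=O(a_n)$, and $\vartheta=f_n(z)+O(a_n^2)$. Since $\vartheta$ is real, the oscillation over $I_n$ of the polynomial $\Im g\big((\Im\mu_0)^2(\sigma+\i)^2\big)$ tends to zero. So this polynomial is constant. If $\alpha$ is the leading coefficient of $g$, the two highest powers of $\sigma$ give $\Im\alpha=\Im(\i\alpha)=0$, a contradiction.
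\end{proof}

\subsection{The first arrival time}
Let $O\subset K$ be open, and let $w$ be a distribution solving \eqref{wave} in $(-\infty,T)\times O$ with $w=0$ for $t<0$. Define $\ta(x)=\inf\{t:(t,x)\in\supp w\}$, with $\ta(x)=T$ if there is no such $t$. This function is lower semicontinuous.

\begin{theorem}\label{thm_uc}
The function $\ta$ is locally Lipschitz, with the constant $A$ of Lemma~\ref{lem_good}.
\end{theorem}

Thus a wave that starts from rest and has not reached $x$ by time $t$ has not reached the points at distance $\ell$ from $x$ in $O$ by time $t-A\ell$.

\begin{proof}
Let $B(x_1,2r)\Subset O$. We must show that $w=0$ where $|x-x_1|<r$ and $t<\ta(x_1)-A|x-x_1|$. Mollifying in $t$ with kernels supported in $t\ge0$, and using ellipticity in $x$, we may assume that $w$ is smooth. Choose a smooth convex $g$ on $[0,2r)$ with $g(\ell)=A\ell$ for $\ell\le r$ and $g\to\infty$ at $2r$. If the claim fails, $\ta(x)+g(|x-x_1|)$ has a minimum less than $\ta(x_1)$, at some $x_0\ne x_1$. So there is a smooth function $\varphi$ with
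\[
\ta(x)\ge\varphi(x)+|x-x_0|^2\ \text{ near }x_0,\qquad \ta(x_0)=\varphi(x_0)<T,\qquad|\nabla\varphi(x_0)|\ge A .
\]

Take $\theta_0$ from Lemma~\ref{lem_good} with $\nu=\nabla\varphi(x_0)$. Let $\chi_0(t)$ equal $1$ near $(-\infty,\varphi(x_0)]$ and $0$ near $T$. For small $h>0$ and $(\theta,x)$ near $(\theta_0,x_0)$, put
\[
W(\theta,x)=\int e^{\i\theta(t-\varphi(x))/h}\chi_0(t)w(t,x)\,\d t .
\]
This function is bounded and holomorphic in $\theta$. Call a quantity \emph{negligible} if it is $O(e^{-c/h})$ with all derivatives, for some $c>0$. Then $W$ is negligible away from $x=x_0$, and $h^2e^{-\i\theta\varphi/h}P(\theta/h)e^{\i\theta\varphi/h}W$ is negligible. Compose this operator with the quantization of the adjugate of its symbol, and divide by $\rho^3$. We get a semiclassical differential operator $\DD(\theta)$ in $x$, polynomial in $\theta$, such that $\DD W$ is negligible. Its principal symbol is the scalar $d=D(x,\xi+\theta\nabla\varphi,\theta)$, which is elliptic for large $\xi$. By the choice of $\theta_0$, there are scalar symbols $e_1$, compactly supported, and $e_2$, of order $-6$, with
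\begin{equation}\label{bezout}
e_1\p_\theta d+e_2d=1\quad\text{for $(\theta,x)$ near $(\theta_0,x_0)$.}
\end{equation}

Let $\chi$ be a cutoff to that neighborhood, equal to $1$ near $(\theta_0,x_0)$. For $\eps>0$ put
\[
Z=\chi e^{-\eps|\theta-\theta_0|^2/h}W,\qquad B=h\p_{\bar\theta}+\eps(\theta-\theta_0).
\]
Both $\DD Z$ and $BZ$ are negligible. We compute in $L^2(\C\times\R^3)$, modulo negligible terms and with constants independent of $\eps$. Let $E_1=\Op(e_1)$. Since $[B,B^*]=2\eps h$ and $E_1\DD$ has a scalar principal symbol,
\[
\|B^*Z\|^2=2\eps h\|Z\|^2,\qquad\|(E_1\DD)^*Z\|^2\le Ch\|Z\|^2 .
\]
On the other hand, $[\DD,B^*]=h\p_\theta\DD$. So by \eqref{bezout},
\[
h(1-Ch)\|Z\|^2\le\big|(E_1[\DD,B^*]Z,Z)\big|=\big|(B^*Z,(E_1\DD)^*Z)\big|\le C\sqrt\eps\,h\|Z\|^2 .
\]
Fix $\eps$ small. Then $\|Z\|=O(e^{-c/h})$. By the mean value property on a small disc, the same is true of $W(\theta_0,\cdot)$ near $x_0$.

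Consider now $\int e^{\i\omega t}\chi_0w\,\d t$, with values in $L^2$ of a small ball around $x_0$. It is entire of exponential type and bounded on $\R$. We have shown that it is $O(e^{-(\varphi(x_0)+c)\gamma})$ on the ray $\R_+\theta_0$. By the Phragm\'en--Lindel\"of principle on the two sides of this ray, the bound holds in the upper half-plane. Then $\ta(x_0)>\varphi(x_0)$ by the Paley--Wiener theorem, which is a contradiction.
\end{proof}

\section{Geometric optics for P waves of complex frequency}

In this section $m$ is smooth near $x=0$ and satisfies (R1), $\zeta_0$ is real with $H(0,\zeta_0)=1$, and $\psi$ is a smooth real weight. All estimates are uniform under small smooth perturbations of $\psi$.

\subsection{A Carleman estimate}
When $\nabla\psi$ is close to the P sheet, H\"ormander's pseudoconvexity condition \cite{Hor} is needed for the P rays only.

\begin{lemma}\label{lem_carl}
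There is $\delta>0$, depending only on $m(0)$, with the following property. Suppose that $|\nabla\psi(0)-\zeta_0|<\delta$ and that over $x=0$,
\begin{equation}\label{pc}
H=\{H,\psi\}=1\quad\Longrightarrow\quad\{H,\{H,\psi\}\}>0 .
\end{equation}
Then there is a neighborhood $O$ of $0$ such that
\[
\|e^{\gamma\psi}u\|\le C\|e^{\gamma\psi}P(\omega)u\|,\qquad u\in C_0^\infty(O),
\]
whenever $\Re\omega>0$, $\gamma$ is large and $\gamma/|\omega|$ is small.
\end{lemma}

\begin{proof}
Put $h=1/|\omega|$, $\theta=h\omega$, $\eta=h\gamma$, $z=e^{-\i\omega\psi}u$ and $P_\psi=h^2e^{-\i\omega\psi}P(\omega)e^{\i\omega\psi}$. Let $\chi(\xi)$ be a cutoff with small support, equal to $1$ near $0$. The form on the right of \eqref{energy} has the symbol $\rho(\Gamma(\xi)+1-\Gamma(\nabla\psi))\ge c|\xi|^2-C\delta$. For small $\delta$ and $O$, G\aa rding's inequality gives
\begin{equation}\label{c1}
\|z\|\le C\eta^{-1}\|P_\psi z\|+C\|\chi(hD)z\| .
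\end{equation}

Near $\supp\chi$, the covector $\xi+\theta\nabla\psi$ is close to $\zeta_0$, and only the P eigenvalue of $\Gamma$ is close to $\theta^2$. Multiplying the symbol of $P_\psi$ by a smooth matrix, we can therefore turn it into the scalar
\[
H(x,\xi+\theta\nabla\psi)-\theta=d_1+\i\eta d_2 .
\]
Here $d_1,d_2$ are real and smooth in $\eta$. At $\eta=0$ they equal $H-1$ and $\{H,\psi\}-1$, evaluated at $\xi+\nabla\psi$. By \eqref{pc}, $Ld_1^2+Ld_2^2+\{d_1,d_2\}\ge c$ near $\supp\chi$, for some $L$. Let $D_j$ be the Weyl quantization of $d_j$, suitably cut off, and let $z_1=\chi(hD)z$. For $\eta/h=\gamma\ge L$, G\aa rding's inequality yields
\begin{align*}
\|(D_1+\i\eta D_2)z_1\|^2&=\|D_1z_1\|^2+\eta^2\|D_2z_1\|^2+\eta(\i[D_1,D_2]z_1,z_1)\\
&\ge ch\eta\|z_1\|^2-Ch^2\|z\|^2 .
\end{align*}
The left side is at most $C\|P_\psi z\|^2+Ch^2\|z\|^2$. So $\|z_1\|\le C(h\eta)^{-1/2}\|P_\psi z\|+C\gamma^{-1/2}\|z\|$. Together with \eqref{c1}, this proves the lemma.
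\end{proof}

The operator $P(\omega)$ is its own transpose. By duality we can solve $P(\omega)r=f$ in $O$ with
\begin{equation}\label{solve}
\|e^{-\gamma\psi}r\|_{L^2(O)}\le C\|e^{-\gamma\psi}f\|_{L^2(O)} .
\end{equation}
Elliptic regularity gives corresponding bounds for derivatives on compact subsets, at the cost of powers of $|\omega|$.

\subsection{Gaussian beams}
We need the classical construction \cite{Ralston} with a slightly complex covector, uniformly as its imaginary part tends to zero. Let $(y,\zeta)$ be real and close to $(0,\zeta_0)$, and let $\eta\ge0$ be small. With a large parameter $\lambda$, put
\[
\xi=\zeta-\i\eta\nabla\psi(y),\qquad\omega=\lambda H(y,\xi),\qquad\tau=\eta\lambda .
\]
Let $p$ be a P polarization at $(y,\xi)$, and let $\varrho(x)$ be the distance to the real ray through $(y,\zeta)$.

\begin{lemma}\label{lem_beam}
Suppose that $\{H,\{H,\psi\}\}(0,\zeta_0)>0$. For every $n$ there are a phase $\Phi$ and an amplitude $a$ supported near $y$, smooth in $(x,y,\zeta,\eta,1/\lambda)$, such that $\Phi(y)=0$, $\nabla\Phi(y)=\xi$, $a(y)=p+O(1/\lambda)$, and
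\begin{gather}
I:=\Im\Phi+\eta(\psi-\psi(y))\ge c\big(\varrho^2+\eta|x-y|^2\big)\quad\text{on }\supp a,\label{phase}\\
P(\omega)\big(e^{\i\lambda\Phi}a\big)=e^{\tau(\psi-\psi(y))}\,O\big(\lambda^{-n}+\lambda^2e^{-c\tau}\big).\label{resid}
\end{gather}
Each derivative in \eqref{resid} costs a factor $\lambda$. The upper bound on $\eta$ does not depend on $n$.
\end{lemma}

\begin{proof}
Choose coordinates $(t,x'')$ in which the ray is $x''=0$, with $t$ the time along it and $t=0$ at $y$. Solve the equation $H(x,\nabla\Phi)=H(y,\xi)$ for $\p_t\Phi$. Look for $\Phi$ as a polynomial of high degree $n'$ in $x''$, with initial value $\xi\cdot(x-y)+\i|x''|^2$ to that order, and impose the equation modulo $O(|x''|^{n'+1})$. This is a system of ordinary differential equations for the coefficients, solvable for small $t$ and smooth in the parameters. The amplitude $\sum\lambda^{-j}a_j$ is found in the same way. Since the P eigenvalue is simple, the P component of $a_j$ solves a scalar transport equation, and the other components are given algebraically by the previous terms. Finally we cut off near $y$.

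For $\eta=0$ we have an ordinary Gaussian beam, so $I\ge c\varrho^2$. For all $\eta$, the function $I$ vanishes to second order at $y$. Differentiating the eikonal equation in $\eta$ at $\eta=0$, we find that on the ray
\[
\p_\eta I=\psi(x(t))-\psi(y)-t\{H,\psi\}(y,\zeta)\ge ct^2 .
\]
Thus $I\ge c\varrho^2+\eta\big(ct^2-C\varrho|x-y|\big)-C\eta^2|x-y|^2$, which gives \eqref{phase} for small $\eta$. The constants here can be taken independent of $n'$ after shrinking the support, because the Hessian of $\Phi$ at $y$ does not depend on $n'$. Estimate \eqref{resid} follows from \eqref{phase}. Its second term comes from the cutoff.
\end{proof}

\section{The inverse problem}

Let $s\in C^\infty(\bar\Omega)$ vanish on $\bo$ and be positive inside. Fix $s_*>0$ and put $\Omega_*=\{s\le s_*\}$. We make the following assumptions about the layered medium $m$.
\begin{itemize}
\item[(A1)] The medium is regular at every point of $\Omega_*$, on both sides of the interfaces, relative to a set of mirrors $\M(x)$ which depend smoothly on $x$ (locally, up to labeling).
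\item[(A2)] We have $\d s\ne0$ on $\Omega_*$, and every interface meeting $\Omega_*$ lies in a level set of $s$.
\item[(A3)] The level sets are strictly convex for the P rays: over $\Omega_*$, $\{H,s\}=0$ implies $\{H,\{H,s\}\}<0$. On an interface, $H$ is taken from the deeper side.
\end{itemize}
The second layered medium $\tilde m$ has its own interfaces. We assume only that $\tilde\cc(x)$ is invariant under $\M(x)$, which is no restriction if $\M=\emptyset$. Extend both media outside $\Omega$ by the same constant one, extend $s$ as a negative function, and put $U_a=\{s<a\}$.

\subsection{Continuation of the data through the known layers}

\begin{lemma}\label{lem_cont}
There is $T$, depending only on $m$, $s$ and $s_*$, with the following property. If $\Lambda^T=\tilde\Lambda^T$, $0\le a\le s_*$ and $m=\tilde m$ in $U_a$, then the two media are matched on $U_a$.
\end{lemma}

\begin{proof}
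Let $u,\tilde u$ be the causal solutions in $\R^3$ with the same smooth source supported in $\R_+\times U_0$. Replace $u$ inside $\Omega$ by the solution for $\tilde m$ with the same boundary values. Since the DN maps agree, the result is $\tilde u$ for $t<T$. So $w=u-\tilde u$ vanishes in $U_0$ for $t<T$. It also solves \eqref{wave} in $U_a$ and starts from rest.

Suppose that $w$ vanishes for $t<T_1$ on the outer side of an interface, or of $\bo$. For those times it is then a weak solution across that surface also for a smooth extension of the inner medium. Theorem~\ref{thm_uc} applies to this extension, since (R2) is an open condition. We follow the integral curves of $\nabla s$, which have bounded length, through the layers one at a time. We find that $w=0$ in $U_a$ for $t<T-T_0$, with $T_0$ independent of $w$, $T$ and $a$.

The Green's functions are symmetric. So for sources in $U_a$, the difference of the solutions vanishes in $U_0$ for $t<T-T_0$. By the same argument it vanishes in $U_a$ for $t<T-2T_0$. Take $T=2T_0+1$.
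\end{proof}

In the next two subsections we work near one point of a level set $\{s=a\}$ with $a<s_*$, assuming that the media are matched on $U=U_a$. We take this point as the origin, subtract $a$ from $s$, and arrange that $\nabla s(0)=e_3$. By Lemma~\ref{lem_surgery}, we may change both media in $U$ so that $m$ becomes smooth near $0$.

\subsection{Recovery of an interface and of the jet below it}

\begin{lemma}\label{lem_jump}
Suppose that $\tilde m(ry)$ tends to a constant medium $m^\sharp$ as $r\to0+$, for every $y$ with $y_3>0$. Then $m^\sharp=m(0)$.
\end{lemma}

\begin{proof}
Put $x=ry$ and use the frequency $\omega/r$, with $\omega\in\i\R_+$ fixed. The rescaled coefficients converge boundedly almost everywhere, so the rescaled resolvents converge strongly from $H^{-1}$ to $H^1$. Denote the limits by $G_0$ and $\tilde G_0$. They belong to the constant medium $m(0)$, and to the medium equal to $m(0)$ for $y_3<0$ and to $m^\sharp$ for $y_3>0$. By \eqref{matched}, $G_0f=\tilde G_0f$ in $\{y_3<0\}$ for all $f\in C_0^\infty(\{y_3<0\})$.

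Take the Fourier transform in $y'=(y_1,y_2)$. For a constant medium, write $\rho\Gamma(\xi',\mu)=A\mu^2+(B+B^T)\mu+E$, where $A_{ik}=\cc_{i3k3}$ and $B_{ik}=\sum_{l\le2}\cc_{i3kl}\xi_l$. The displacement and $-\i$ times the traction form a vector $\mathbf u$ with $-\i\p_3\mathbf u=\N\mathbf u$, where
\[
\N(\xi',\omega)=\begin{pmatrix}-A^{-1}B&A^{-1}\\ \rho\omega^2-E+B^TA^{-1}B&-B^TA^{-1}\end{pmatrix}
\]
is the Stroh matrix \cite{Tanuma}. Its eigenvalues are the roots $\mu$ of $D(\xi',\mu,\omega)$, and its eigenspaces are isomorphic to the kernels of $\Gamma-\omega^2$. Every solution decaying as $y_3\to\infty$ is produced by some $f$, as one sees by cutting it off in $y_3<0$. Hence the three dimensional spaces of Cauchy data of decaying solutions are the same for $\N$ and $\N^\sharp$. If $\Pi_j$ are the spectral projections of $\N$, this gives
\begin{equation}\label{offdiag}
\Pi_i\N^\sharp\Pi_j=0
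\end{equation}
when the roots are simple and $\Im\mu_j>0>\Im\mu_i$.

We continue \eqref{offdiag} analytically in $(\xi',\omega)$. If $e_3$ is not normal to a mirror, (R3) shows that it holds for all $i\ne j$. Otherwise the roots are $\pm\mu_1,\pm\mu_2,\pm\mu_3$. Join $e_3$ to a point of $X_0$ with $\xi_3=0$. By (R2), on this line $0$ is a double root and the other four roots are simple. So the monodromy group contains a transposition $\mu_j\leftrightarrow-\mu_j$. Being transitive, it contains all three, and again \eqref{offdiag} holds for all $i\ne j$.

Thus $\N^\sharp$ commutes with $\N$. As in Lemma~\ref{lem_cyclic}, $\N^\sharp=\sum_{j\le5}f_j(\xi',\omega)\N^j$ with entire $f_j$. Scaling $(\xi',\omega)$ by $\lambda$ multiplies both matrices by $\lambda$ and conjugates them by $\operatorname{diag}(1,\lambda)$. So $f_j$ is homogeneous of degree $1-j$, and $\N^\sharp=f_0+f_1\N$. The symmetries of an elastic tensor give $A^{-1}Be_3=(\xi',0)$ for each medium. Applying the upper left blocks to $e_3$, we get $f_1=1$ and $f_0=0$. The matrix $\N$ determines $\rho$ and $\Gamma$.
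\end{proof}

\begin{lemma}\label{lem_jet}
Suppose that $\tilde m$ is smooth on $\{s\ge0\}$ near $0$. Then $\tilde m-m$ vanishes to infinite order on $\{s=0\}$ near $0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_jump}, the difference vanishes on $\{s=0\}$. Suppose that it equals $s^j\dot m(x)$ for $s\ge0$, with $j\ge1$ and $\dot m$ smooth. It is enough to show that $\dot m(0)=0$, since the argument applies to nearby points too.

Rescale as above, and take $f,g\in C_0^\infty(\{y_3<0\})$. By \eqref{matched}, $\langle(\tilde P-P)Gf,\tilde Gg\rangle=\langle(G-\tilde G)f,g\rangle=O(r^\infty)$. The solutions converge in $H^1$, and by \eqref{energy} they decay exponentially in $H^1$, uniformly in $r$. Divide by $r^j$ and pass to the limit. With $u=G_0f$ and $v=G_0g$, we get
\[
\int_{y_3>0}y_3^j\big(\dot\cc(0)(\nabla u,\nabla v)-\omega^2\dot\rho(0)\,u\cdot v\big)\d y=0 .
\]
Translate $g$ in $y'$ and take the Fourier transform. This gives the same identity, integrated in $y_3$ only, for $u=pe^{\i\omega\zeta\cdot y}$ and $v=p'e^{-\i\omega\zeta'\cdot y}$. Here $\omega\zeta=(\xi',\mu)$ and $\omega\zeta'=(\xi',\mu')$, with any roots such that $\Im\mu>0>\Im\mu'$. Hence $\A(\zeta,\zeta')\dot m(0)=0$, and this extends to nearby complex $(\xi',\omega)$. Now apply Proposition~\ref{pr_amp} or Proposition~\ref{pr_mirror} with $\kappa=e_3$.
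\end{proof}

\subsection{Recovery below a convex surface}

\begin{lemma}\label{lem_local}
Suppose that $m$ and $\tilde m$ are both smooth near $0$. Then $m=\tilde m$ near $0$.
\end{lemma}

\begin{proof}
Let $\dot m=\tilde m-m$, which is supported in $\{s\ge0\}$, and suppose that $0\in\supp\dot m$. Note that $H$ and $\tilde H$ have the same jet over $0$.

\emph{Step 1. The weights.} Let $\zeta_0$ be any real covector with $H(0,\zeta_0)=1$ and $V(0,\zeta_0)\cdot e_3=0$. All choices in this step and the next can be made uniformly in $\zeta_0$. Let $\phi$ solve $H(x,\nabla\phi)=1$ with $\phi(0)=0$ and $\nabla\phi(0)=\zeta_0$. Put
\[
\Psi=\beta(s+\eps|x|^2),\qquad N=\nabla\Psi(0)=\beta e_3 .
\]
By (A3), we can fix $\eps>0$ so that $\{H,\{H,\Psi\}\}\le-c\beta$ near $(0,\pm\zeta_0)$.

We claim that for small $\beta>0$, the weight $\phi-\Psi/2$ satisfies \eqref{pc}. Indeed, let $H=\{H,\phi-\Psi/2\}=1$ at $(0,\zeta)$. Then \eqref{convex} gives
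\[
c|\zeta-\zeta_0|^2\le-V(\zeta)\cdot N/2\le C\beta|\zeta-\zeta_0|,
\]
so $\zeta-\zeta_0=O(\beta)$. On $\{H=1\}$, the function $1-\{H,\phi\}$ vanishes to second order on the graph of $\nabla\phi$, and this graph is invariant under the flow. Hence $\{H,\{H,\phi\}\}(0,\zeta)=O(\beta^2)$, and the claim follows. The same holds for $-\phi-\Psi/2$, with $-\zeta_0$ in place of $\zeta_0$. We fix such a $\beta$. Lemma~\ref{lem_carl} now applies to both weights and both media, and so does Lemma~\ref{lem_beam} at $\pm\zeta_0$.

For $y$ near $0$ and $b$ near $\zeta_0$, we use the perturbed weights
\[
\phi_b=\phi+(b-\nabla\phi(y))\cdot x,\qquad\psi_1=-\phi_b-\Psi/2,\qquad\psi_2=\phi_b-\Psi/2 .
\]

\emph{Step 2. An integral estimate.} For small $r$, choose a cutoff $\chi$ which equals $1$ near $\{s\ge0,\ \Psi\le r^2\}$ and is supported in $\{\Psi>-r^2/4\}\cap B(0,C_0r)$. Suppose that $Pu_1=\tilde Pu_2=0$ near $\supp\chi$, and that $|u_j|+|\nabla u_j|\le C|\omega|e^{\tau\psi_j}$ there. We claim that if $r$ is small, and then $(y,b,\gamma/\tau)$ is close enough to $(0,\zeta_0,1)$, we have
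\begin{equation}\label{ident}
\Big|\int\chi^2\big(\dot\cc(\nabla u_1,\nabla u_2)-\omega^2\dot\rho\,u_1\cdot u_2\big)\d x\Big|\le C|\omega|^Ce^{-\tau r^2/4}.
\end{equation}

Put $F_1=[P,\chi]u_1$ and $F_2=[\tilde P,\chi]u_2$. Then
\[
\langle(\tilde P-P)\chi u_1,\chi u_2\rangle=\langle(G-\tilde G)F_1,F_2\rangle .
\]
The left side differs from the integral in \eqref{ident} by terms supported in $\{\Psi\ge r^2\}$, which satisfy the required bound. Split $F_j=F_j'+F_j''$, with $F_j'$ vanishing outside $U$ and $F_j''$ supported in $\{\Psi\ge r^2\}$. By \eqref{matched}, the pair $F_1',F_2'$ contributes $O(|\omega|^Ce^{-\gamma+Cr\tau})$.

For the other three terms we use \eqref{agmon}. With $c_1$ small and suitable constants $C_j$, the function
\[
\varphi=(1-C_1r^2)\max\big(\min(\phi,\,C_2r-c_1|x|),\,-C_3r\big)
\]
is constant outside a ball of radius $O(r)$ and equals $\phi+O(r^3)$ on $\supp\chi$. Since $\dot m=O(r^2)$ on that ball, both $H(x,\nabla\varphi)$ and $\tilde H(x,\nabla\varphi)$ are at most $1-r^2$. Under our assumptions, $|\gamma\varphi/\tau-\phi_b|\le r^2/16$ on $\supp\chi$. Measure $F_1$ with the weight $e^{\gamma\varphi}$ and $F_2$ with $e^{-\gamma\varphi}$. Up to powers of $|\omega|$, the norm of $F_j'$ is then at most $e^{3\tau r^2/16}$, and that of $F_j''$ is at most $e^{-7\tau r^2/16}$. This proves \eqref{ident}. We fix $r$ and $\chi$.

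\emph{Step 3. A dominant wave packet.} Let $q=\chi^2e^{-\tau\Psi}\dot m$, with $\tau\to\infty$. Then $\|q\|_{H^1}\le C\tau$, and $\|q\|\ge e^{-o(\tau)}$ because $0\in\supp\dot m$. Split frequency space into the ball $S_\tau=\{|k|\le\tau\}$ and the shells $S_\lambda=\{\lambda/2<|k|\le\lambda\}$, $\lambda=2\tau,4\tau,\dots$. At least half of the mass of $\hat q$ lies in $|k|\le C\tau/\|q\|$. So there is $\lambda$ with
\begin{equation}\label{lambda}
\tau\le\lambda\le e^{o(\tau)},\qquad\|\hat q\|_{L^2(S_\lambda)}\ge\lambda^{-1}\|q\| .
\end{equation}

Fix $g\in C_0^\infty$ with $\int g\neq0$, and put
\[
F(y,k)=\int q(y+\lambda^{-1/2}z)\,e^{\i k\cdot z/\sqrt\lambda}g(z)\,\d z .
\]
We have $|F|\le C\lambda^{3/4}\|q\|$ everywhere. By Plancherel's theorem and \eqref{lambda}, $|F|\ge c\lambda^{-7/4}\|q\|$ at some point with $\dist(k,S_\lambda)\le\sqrt\lambda$. Let $(y_*,k_*)$ maximize $|F|\exp\big(-\lambda^{-3/4}\dist(k,S_\lambda)\big)$, and put $F_*=|F(y_*,k_*)|$. Then
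\begin{equation}\label{Fstar}
F_*\ge\lambda^{-2}\|q\|\ge e^{-o(\tau)},\qquad\dist(k_*,S_\lambda)=o(\lambda).
\end{equation}
Also $y_*\to0$, since $q$ is exponentially small outside any neighborhood of $0$. For all $y$ and $l$,
\[
|F(y,k_*+\sqrt\lambda\,l)|\le F_*\min\big(e^{\lambda^{-1/4}|l|},\lambda^3\big)\le C(1+|l|)^{12}F_* .
\]
By the inversion formula for the windowed Fourier transform, the functions
\[
q_\tau(z)=F_*^{-1}q(y_*+\lambda^{-1/2}z)\,e^{\i k_*\cdot z/\sqrt\lambda}
\]
are bounded in $\mathcal S'$. Along a sequence, $q_\tau\to q_\infty$, $k_*/\lambda\to k_0$ and $\tau/\lambda\to\eta$. We have $|\langle q_\infty,g\rangle|=1$, and the values of $q_\infty$ are invariant under $\M(0)$. By \eqref{Fstar},
\[
\kappa:=k_0+\i\eta N\ne0 .
\]

\emph{Step 4. Pairs of P waves.} Choose $\zeta_0$ so that $V(0,\zeta_0)$ is orthogonal to $k_0$ as well as to $N$. For real vectors $a$ and $b$, put
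\[
\xi_\pm=a+\i\eta b\pm\kappa/2,\qquad f=H(0,\xi_+)-H(0,\xi_-),\qquad\mathcal F(a,b)=(\Re f,\ \eta^{-1}\Im f).
\]
The last expression is smooth in $\eta$, and for $\eta=0$ it is understood as a limit. We claim that for large $L$, the map $\mathcal F$ has a zero, with $a/L$ and $b$ as close to $\zeta_0$ as we wish, at which it is a submersion.

If $k_0$ and $N$ are independent, take $b=\zeta_0$ and $a=L\zeta$ with $H(0,\zeta)=1$. As $L\to\infty$, $\mathcal F$ tends in $C^1$ to $(V(\zeta)\cdot k_0,V(\zeta)\cdot N)$. This has a nondegenerate zero at $\zeta_0$, by strict convexity. If $k_0=\sigma N$, take $a=L\zeta_0+\alpha N$ and $b=\zeta_0+\alpha'N$. Then $L\mathcal F$ tends in $C^1$ to
\[
\nabla_\xi^2H(0,\zeta_0)(N,N)\,\big(\sigma\alpha-\eta^2\alpha',\ \alpha+\sigma\alpha'\big),
\]
which is an invertible linear function of $(\alpha,\alpha')$. This proves the claim. In both cases $\eta^{-1}\Im H(0,\xi_+)\to1$. We fix $L$ large.

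To each zero of $\mathcal F$ near the one just found, attach the pair $(\zeta,\zeta')=(\xi_+,\xi_-)/H(0,\xi_+)$ of points of $X$. If $\eta>0$, these zeros fill an open part of the complex surface $f=0$. If $\eta=0$, the vectors $V(\xi_+)$ and $V(\xi_-)$ are not parallel. The second equation can then be solved for $b$, and the zeros fill an open part of the real surface $f=0$. In either case, an amplitude vanishing at all these pairs vanishes on an open subset of $Y_\kappa$. If $\kappa$ is normal to a mirror $R$, then $\zeta'=R\zeta$. Indeed, $R\zeta_0=\zeta_0$ in that case, and a line of direction $\kappa$ meets $X$ only twice near $\zeta_0$.

\emph{Step 5. The limit.} Fix one of these zeros, and fix $z_0,l\in\R^3$. Put $y=y_*+\lambda^{-1/2}z_0$ and $k=k_*+\sqrt\lambda\,l$. Since $\mathcal F$ is a submersion, there are $(a_\tau,b_\tau)\to(a,b)$ such that
\[
\xi_\pm^\tau=a_\tau+\i\frac\tau\lambda b_\tau\pm\frac{k+\i\tau\nabla\Psi(y)}{2\lambda}\qquad\text{satisfy}\qquad H(y,\xi_+^\tau)=\tilde H(y,\xi_-^\tau)=:\omega/\lambda .
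\]
Use the weights of Step 1 with $b=b_\tau$. Then $\lambda\Im\xi_+^\tau=-\tau\nabla\psi_1(y)$ and $\lambda\Im(-\xi_-^\tau)=-\tau\nabla\psi_2(y)$. Moreover $\gamma/\tau$ is close to $1$, and $\gamma/|\omega|=O(1/L)$.

Apply Lemma~\ref{lem_beam}, with the large parameter $L\lambda$, to $(m,\psi_1,\xi_+^\tau/L)$ and to $(\tilde m,\psi_2,-\xi_-^\tau/L)$. Remove the errors by \eqref{solve}. Since $e^{-c\tau}=O(\lambda^{-\infty})$ by \eqref{lambda}, we obtain exact solutions near $\supp\chi$ of the form
\[
u_j=e^{\tau\psi_j(y)}e^{\i L\lambda\Phi_j}a_j+r_j,\qquad|r_j|+|\nabla r_j|\le C\lambda^{-5}e^{\tau\psi_j}.
\]
The product of the two exponential factors is $e^{-\tau\Psi(x)}e^{\i\lambda\Theta(x)}$, where $\Theta(y)=0$ and $\nabla\Theta(y)=k/\lambda$. By \eqref{phase}, $\Im\Theta\ge c|x-y|^2$ uniformly in $\tau$. This is immediate if $\eta>0$. If $\eta=0$, it holds because the two rays cross at an angle bounded away from zero.

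Insert $u_1,u_2$ in \eqref{ident} and divide by $\omega^2$. We get
\[
\int e^{\i\lambda\Theta(x)}\,\mathfrak a_\tau(x)q(x)\,\d x=O(\lambda^{-5})\|q\|+O(\lambda^Ce^{-c\tau}).
\]
Here the linear functionals $\mathfrak a_\tau(x)$ are bounded in $C^\infty$, and $\mathfrak a_\tau(y)\to\A(\zeta,\zeta')$. By \eqref{lambda} and \eqref{Fstar}, the right side is $o(\lambda^{-3/2}F_*)$. Substitute $x=y_*+\lambda^{-1/2}z$. Up to a constant of modulus one, the factor multiplying $q_\tau$ converges in $\mathcal S$, and so
\[
\Big\langle\A(\zeta,\zeta')q_\infty,\ e^{\i l\cdot(z-z_0)+\i(z-z_0)\cdot E(z-z_0)/2}\Big\rangle=0 .
\]
The matrix $E$ is the limit of the Hessians of $\Theta$. It does not depend on $z_0$ or $l$, and $\Im E>0$. As $z_0$ and $l$ are arbitrary, $\A(\zeta,\zeta')q_\infty=0$.

This holds for all pairs from Step 4. By Proposition~\ref{pr_amp} or Proposition~\ref{pr_mirror}, $\langle q_\infty,g\rangle=0$, which contradicts Step 3.
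\end{proof}

\subsection{Recovery in all layers}
We can now prove the main result.

\begin{theorem}\label{thm_main}
Let $m$ be a layered medium satisfying \textup{(A1)--(A3)}. There is $T<\infty$ with the following property. Let $\tilde m$ be any layered medium whose stiffness tensor is invariant under $\M(x)$ for $x\in\Omega_*$. If $\Lambda^T=\tilde\Lambda^T$, then in $\{s<s_*\}$ the two media have the same interfaces, and
\[
\rho=\tilde\rho,\qquad\cc=\tilde\cc .
\]
\end{theorem}

\begin{proof}
Take $T$ from Lemma~\ref{lem_cont}. Let $a\in[0,s_*]$ be the largest number with $m=\tilde m$ in $U_a$, and suppose that $a<s_*$. The media are matched on $U_a$. Let $x_0$ be a point with $s(x_0)=a$.

Near $x_0$, the interfaces of $\tilde m$ do not enter $U_a$. If one of them passes through $x_0$, it is therefore tangent to the level set. So Lemma~\ref{lem_jump} applies in all cases, and $m$ and $\tilde m$ have the same limit at $x_0$ along the inward normal. Hence $\tilde m$ jumps at $x_0$ exactly when $m$ does. If $x_0$ is on an interface of $m$, this is true at all nearby points of the level set, and the two interfaces coincide near $x_0$. In every case, $\tilde m$ is smooth on $\{s\ge a\}$ near $x_0$.

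Change both media in $U_a$ so that $m$ is smooth near $x_0$. By Lemma~\ref{lem_jet}, $\tilde m$ is then smooth there too, and by Lemma~\ref{lem_local} the two media agree near $x_0$. The level set is compact, so the original media agree in $U_{a'}$ for some $a'>a$. This contradicts the choice of $a$.
\end{proof}

\begin{remark}
Suppose that $m$ is regular on $\bar\Omega$, that the only critical point of $s$ is a nondegenerate maximum, and that (A2), (A3) hold for all $s_*<\max s$. The integral curves of $\nabla s$ then have bounded length. So one finite $T$ serves for all $s_*$, and $\Lambda^T$ determines $m$ in all of $\Omega$. An example is a ball with concentric spherical interfaces, filled with media that are $C^1$ close to constant ones. The constant tensors have to satisfy (R1) and avoid the exceptional set of Proposition~\ref{pr_generic}. They need not be related to each other, so any of the layers may be slow and trap waves.
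\end{remark}

\section{Regularity is generic}

Let $\M$ be one of the following sets of mirrors of the cube $[-1,1]^3$: the empty set (triclinic media), one coordinate plane (monoclinic), the three coordinate planes (orthotropic), these together with $\xi_1=\pm\xi_2$ (tetragonal), the three planes $\xi_i=\xi_j$ (trigonal), or all nine mirrors (cubic). Let $\mathcal C_\M$ be the space of elastic tensors invariant under $\M$.

\begin{proposition}\label{pr_generic}
Conditions \textup{(R2)--(R4)} hold outside a proper algebraic subset of $\mathcal C_\M$.
\end{proposition}

The remaining condition (R1) is open, and it holds near every isotropic stiffness tensor.

\begin{proof}
We work over $\C$ and take $\rho=1$. The cubic tensors belong to every $\mathcal C_\M$.

\emph{Step 1. Condition \textup{(R4)}.} It is Zariski open, so one cubic example is enough. Let $\Gamma_{ii}=a\,\xi\cdot\xi$ and $\Gamma_{ij}=\xi_i\xi_j$ for $i\ne j$, with $a$ large. A line in $X$ is the graph of a linear form $\omega$ over a plane $\Pi\subset\C^3$. On $\Pi$, the quadratic form $y=\omega^2-a\,\xi\cdot\xi$ then satisfies
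\[
y\big(y^2-\xi_1^2\xi_2^2-\xi_1^2\xi_3^2-\xi_2^2\xi_3^2\big)=2\xi_1^2\xi_2^2\xi_3^2 .
\]
Suppose that $\Pi$ is not a coordinate plane. Then $y$ can vanish only where some $\xi_i$ does, and such a zero is double if only one $\xi_i$ vanishes there. If the $\xi_i$ are pairwise independent on $\Pi$, we get $y=\alpha\xi_1^2$, say. The equation gives $\alpha=-2$ and $\xi_2^2+\xi_3^2=4\xi_1^2$, which is impossible. If $\xi_2=\mu\xi_1$ on $\Pi$, then $y$ vanishes at $\xi_1=0$, so again $y=\alpha\xi_1^2$. Now $\alpha^2=\mu^2$ and $\alpha(1+\mu^2)=-2\mu^2$, whence $\mu=\pm1$. So $\Pi$ is real in all cases. On its real points $\omega^2$ is positive definite, being an eigenvalue of $\Gamma$. It cannot be the square of a linear form.

\emph{Step 2. A criterion for \textup{(R3)}.} Assume (R2), so that all the monodromy groups are transitive. We use two facts from the tables in \cite{DM}. A transitive group of degree five containing an odd permutation is doubly transitive, and so is every primitive group of degree six.

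Let $\kappa\notin X_0$. If the group has blocks of size three, the projection factors through a double covering of $\PP^1$. A branch point of the latter gives a line meeting $X_0$ in at most three points, against (R2). If the group has blocks of size two, $X_0$ has an involution preserving the lines through $\kappa$. Automorphisms of a smooth plane sextic are linear, so this is a reflection with center $\kappa$. Therefore (R3) follows from (R2) together with
\begin{itemize}
\item[(a)] for $\kappa\in X_0$, the discriminant of the quintic $t\mapsto\det\Gamma(\xi+t\kappa)$ is not the square of a polynomial in $\xi$;
\item[(b)] every projective involution of $X_0$ belongs to $\M$.
\end{itemize}
These conditions define a constructible subset of $\mathcal C_\M$. It remains to show that it is Zariski dense.

\emph{Step 3. Three conics.} Fix a large $\nu$, and let $\cc_0$ be the cubic tensor with $\Gamma=\operatorname{diag}(g_1,g_2,g_3)$, where $g_i=\xi\cdot\xi-(2+\nu^2)\xi_i^2$. Its curve consists of three smooth conics crossing at twelve nodes. The nodes on $g_1=g_2=0$ are $(1,\pm1,\pm\nu)$.

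Up to symmetry, a line meeting this curve in at most three points would be of one of the following kinds.
\begin{itemize}
\item It is tangent to all three conics. But the three dual conics are linearly independent diagonal forms, so they have no common point.
\item It joins two nodes on $g_1=g_2=0$ and is tangent to $g_3=0$. But $g_3$ is nondegenerate on $\xi_2=\xi_1$ and on $\xi_3=\nu\xi_1$.
\item It contains one node from each pair of conics. But the determinant of three such nodes is $\pm\nu^3+O(\nu^2)$.
\item It is the tangent $(1+\nu^2)\xi_1=\xi_2+\nu\xi_3$ to $g_1=0$ at $(1,1,\nu)$, and it also touches $g_3=0$ or contains a node $(\pm\nu,1,\pm1)$. Substitution shows that it does neither.
\end{itemize}
So the second part of (R2) holds at $\cc_0$, and hence near it.

Condition (a) is open as well, and we check it at $\cc_0$. Suppose that $\kappa$ lies only on the first conic. Up to a nonzero square, the discriminant is the product of the equations of the tangents from $\kappa$ to the other two conics. It can be a square only if $\kappa$ lies on two of their common tangents. Those points are $(0,1,\pm1)$, $(1,\pm\sigma,0)$ and $(1,0,\pm\sigma)$, with $\sigma^2=-\nu^2/(1+\nu^2)$, and $g_1$ vanishes at none of them. If $\kappa$ is a node, only the two distinct tangents to the third conic appear, and the discriminant is not a square either.

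The coordinate triangle is the common self-polar triangle of the conics, and the eigenvalues of $g_2$ relative to $g_1$ have distinct moduli. So the projective automorphisms of the curve are the signed permutations. Their involutions are the nine mirrors of the cube.

\emph{Step 4. Smoothing the nodes.} Let $\cc'$ be the tensor with the form
\[
\sum_{i<j}\sum_\pm w_{ij}^\pm(p_i\pm p_j)^2(\xi_i\pm\xi_j)^2,\qquad w_{ij}^\pm>0 .
\]
Its six coefficients are attached to the face diagonals of the cube. Choose them constant on the orbits of the group generated by $\M$, and different on different orbits. Then $\cc'\in\mathcal C_\M$. In each of our six cases, every mirror outside $\M$ moves some face diagonal to another orbit.

For $\cc_0+\eps\cc'$ we have
\[
\det\Gamma=\prod_i(g_i+\eps\Gamma'_{ii})-\eps^2\sum_{i<j}g_k(\Gamma'_{ij})^2+O(\eps^3),
\]
where $k$ is the third index. Near a node $n$ on $g_i=g_j=0$, in an affine chart through $n$, this function has one critical point. The critical value is $-\eps^2g_k(n)\Gamma_{ij}'(n)^2+O(\eps^3)$. Here $g_k(n)\neq0$ is the same for all nodes, and $|\Gamma'_{ij}(n)|=4w_{ij}^\pm$ if $n_j=\pm n_i$. So the curve is nonsingular for small $\eps\ne0$.

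Suppose that it has an involution $R_\eps\notin\M$ for a sequence $\eps\to0$. A nodal sextic is a stable point for the action of $\mathrm{PGL}_3$ \cite{Shah}, and the action is proper on the stable locus \cite{GIT}. So a subsequence of $R_\eps$ converges to a mirror $R$ of the cube. The limit must preserve the leading terms of the critical values, and hence $R\in\M$. Then $RR_\eps$ is an automorphism of a curve of genus ten, so it has bounded order, and it tends to the identity. Thus $R_\eps=R$ eventually, a contradiction.

The same reasoning applies to all tensors in $\mathcal C_\M$ close to $\cc'$. So (R2), (a) and (b) hold on a Zariski dense set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHKU} S.~Bhattacharyya, M.~V. de~Hoop, V.~Katsnelson and G.~Uhlmann, \emph{Recovery of piecewise smooth density and Lam\'e parameters from high-frequency exterior Cauchy data}, arXiv:2203.08735.

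\bibitem{CHKU} P.~Caday, M.~V. de~Hoop, V.~Katsnelson and G.~Uhlmann, \emph{Recovery of discontinuous Lam\'e parameters from local dynamic boundary data}, arXiv:1903.05553.

\bibitem{CNO} C.~I. C\^arstea, G.~Nakamura and L.~Oksanen, \emph{Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain}, arXiv:1903.01178.

\bibitem{HILV} M.~V. de~Hoop, J.~Ilmavirta, M.~Lassas and A.~V\'arilly-Alvarado, \emph{Reconstruction of generic anisotropic stiffness tensors from partial data around one polarization}, arXiv:2307.03312.

\bibitem{HNZ} M.~V. de~Hoop, G.~Nakamura and J.~Zhai, \emph{Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map}, arXiv:1803.01091.

\bibitem{HUV} M.~V. de~Hoop, G.~Uhlmann and A.~Vasy, \emph{Recovery of material parameters in transversely isotropic media}, arXiv:1902.09394.

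\bibitem{DDDZ} H.~Diao, Y.~Dong, U.~Durdiev and W.~Zhou, \emph{Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity}, arXiv:2611.07642.

\bibitem{DM} J.~D. Dixon and B.~Mortimer, \emph{Permutation groups}, Springer, 1996.

\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura and D.~Tataru, \emph{Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems}, Stud. Math. Appl. \textbf{31}, North-Holland, 2002, 329--349.

\bibitem{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985, Chapter~XXVIII.

\bibitem{ISSW} J.~Ilmavirta, M.~Salo, H.~Schl\"uter and D.~Windisch, \emph{Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map}, arXiv:2611.04856.

\bibitem{GIT} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem{OA} OpenAI, \emph{Global uniqueness for the smooth isotropic elasticity inverse problem}, preprint, 2026.

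\bibitem{Plis} A.~Pli\'s, \emph{A smooth linear elliptic differential equation without any solution in a sphere}, Comm. Pure Appl. Math. \textbf{14} (1961), 599--617.

\bibitem{Ralston} J.~Ralston, \emph{Gaussian beams and the propagation of singularities}, MAA Stud. Math. \textbf{23} (1982), 206--248.

\bibitem{RZ} L.~Robbiano and C.~Zuily, \emph{Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients}, Invent. Math. \textbf{131} (1998), 493--539.

\bibitem{Shah} J.~Shah, \emph{A complete moduli space for K3 surfaces of degree 2}, Ann. of Math. \textbf{112} (1980), 485--510.

\bibitem{SUV16} P.~Stefanov, G.~Uhlmann and A.~Vasy, \emph{Boundary rigidity with partial data}, J. Amer. Math. Soc. \textbf{29} (2016), 299--332.

\bibitem{SUV} P.~Stefanov, G.~Uhlmann and A.~Vasy, \emph{The transmission problem in linear isotropic elasticity}, arXiv:1904.03842.

\bibitem{Tanuma} K.~Tanuma, \emph{Stroh formalism and Rayleigh waves}, J. Elasticity \textbf{89} (2007), 5--154.

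\bibitem{Tataru} D.~Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

\bibitem{UV} G.~Uhlmann and A.~Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. \textbf{205} (2016), 83--120.

\bibitem{Zou} Y.~Zou, \emph{Partial global recovery in the elastic travel time tomography problem for transversely isotropic media}, arXiv:1910.01052.

\end{thebibliography}

\end{document}
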